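\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Obs}[thm]{Observation}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diam}{Diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Prob}{\mathbb{P}_2}
\newcommand{\W}{\mathbb{W}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\HM}{\mathbf{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}

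\begin{document}
\title{Bi-Lipschitz rigidity of compact Wasserstein spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23, 49Q22, 51F30}
\keywords{Wasserstein distance, bi-Lipschitz map, rigidity, currents}

\begin{abstract}
Let $M$ and $N$ be closed Riemannian manifolds of dimension at least two. We prove that the quadratic Wasserstein spaces $\Prob(M)$ and $\Prob(N)$ are bi-Lipschitz equivalent if and only if $M$ and $N$ are, and with the same constants. In fact every bi-Lipschitz homeomorphism between them, whatever its distortion, sends Dirac deltas to Dirac deltas and acts on each measure as the push-forward by a bi-Lipschitz map of its support. The same holds for homeomorphisms between open subsets. Hence any ball of $\Prob(M)$ determines $M$, and any isometry between connected open subsets comes from an isometry of the manifolds. The main tool is a linear isomorphism between spaces of divergence-free fields, which a bi-Lipschitz homeomorphism induces at every measure.
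\end{abstract}

\maketitle

\section{Introduction and statement of results.}

The Wasserstein space $\Prob(M)$ of a closed Riemannian manifold $M$ contains an isometric copy of $M$, the set of Dirac deltas. Its topology nevertheless remembers nothing about $M$: by Keller's theorem \cite{Kel} all these spaces are homeomorphic to the Hilbert cube. One would like to know how much of the metric is needed to recover the manifold, and which maps of $\Prob(M)$ can be described by maps of $M$.

For isometries this is well understood. Kloeckner \cite{Klo} found isometries of $\Prob(\R^n)$ that are not push-forwards, while Bertrand and Kloeckner \cite{BK} showed that there are none over negatively curved Hadamard manifolds. Santos-Rodr\'iguez \cite{SR}, whose paper is our starting point, proved that isometries preserve Dirac deltas over a class of compact spaces that includes closed manifolds, and obtained rigidity in positive curvature and for rank one symmetric spaces. Further cases appear in \cite{GTV,CGKS,BSTV}. Recently Lenze \cite{Len} determined the isometry group of $\Prob(M)$ for every complete Riemannian manifold.

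These proofs rest on geodesics, angles or exact values of the distance, and a bi-Lipschitz map preserves none of them. Kloeckner \cite{Klo2} showed that the bi-Lipschitz class of $\Prob(M)$ determines $\dim M$. We ask whether it determines $M$.

Throughout the paper $M$ and $N$ are closed connected smooth Riemannian manifolds of dimension at least two. A map $f$ is \emph{$(a,b)$-bi-Lipschitz}, for $0<a\le b$, if $a\,d(x,x')\le d(f(x),f(x'))\le b\,d(x,x')$ for all $x,x'$. We write $\#\mu\in\mathbb N\cup\{\infty\}$ for the cardinality of $\supp\mu$. Our first result locates the Dirac deltas.

\begin{thmx}\label{teo:A}
Let $\Phi:U\to V$ be a bi-Lipschitz bijection between non-empty open sets $U\subset\Prob(M)$ and $V\subset\Prob(N)$. Then $\#\Phi(\mu)=\#\mu$ for every $\mu\in U$. In particular $\Phi(\mu)$ is a Dirac delta if and only if $\mu$ is.
\end{thmx}

No bound on the distortion $b/a$ is assumed. A bi-Lipschitz map may fix every Dirac delta without being the identity (Example \ref{ex.meanfield}), so $\Phi$ need not be the push-forward by a single map. It is, however, the push-forward by a map that depends on the measure.

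\begin{thmx}\label{teo:B}
Let $\Phi:U\to V$ be as in Theorem \ref{teo:A}, with constants $(a,b)$. Then there are $(a,b)$-bi-Lipschitz bijections $T_\mu:\supp\mu\to\supp\Phi(\mu)$ such that
\[
\Phi(\mu)=(T_\mu)_\#\mu\qquad\text{for all }\mu\in U.
\]
Moreover, put $r(\mu)=\min\{\dist(\mu,U^c),\,b^{-1}\dist(\Phi(\mu),V^c)\}\in(0,\infty]$. Every transport plan $\pi$ from $\mu$ to a measure $\mu'$ with $\int d^2\,d\pi<r(\mu)^2$ satisfies
\begin{equation}\label{eq.plans}
a^2\int d^2(x,x')\,d\pi\le\int d^2(T_\mu x,T_{\mu'}x')\,d\pi\le b^2\int d^2(x,x')\,d\pi .
\end{equation}
\end{thmx}

When $U$ and $V$ are the whole spaces, \eqref{eq.plans} holds for all plans and implies in turn that $\Phi$ is $(a,b)$-bi-Lipschitz. So Theorem \ref{teo:B} characterizes these homeomorphisms. Applying it to a measure of full support answers our question.

\begin{cor}\label{cor.main}
The following are equivalent.
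\begin{enumerate}
\item There is an $(a,b)$-bi-Lipschitz bijection $M\to N$.
\item There is an $(a,b)$-bi-Lipschitz bijection $\Prob(M)\to\Prob(N)$.
\item There is an $(a,b)$-bi-Lipschitz bijection from a non-empty open subset of $\Prob(M)$ onto an open subset of $\Prob(N)$.
\end{enumerate}
In particular $M\mapsto\Prob(M)$ preserves the Lipschitz distance.
\end{cor}

By Sullivan's theorem \cite{Sul} it follows that, in dimensions other than four, $\Prob(M)$ and $\Prob(N)$ are bi-Lipschitz equivalent exactly when $M$ and $N$ are homeomorphic. In dimension four they distinguish some homeomorphic manifolds, by the examples of Donaldson and Sullivan \cite{DoS}.

The case $a=b=1$ also gives something new.

\begin{thmx}\label{teo:C}
Every isometry from a non-empty connected open subset of $\Prob(M)$ onto an open subset of $\Prob(N)$ is the restriction of $F_\#$ for an isometry $F:M\to N$.
\end{thmx}

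For globally defined isometries this is due to Lenze \cite{Len}, after the cases treated in \cite{SR,GTV}.

The idea behind Theorem \ref{teo:A} can be seen on a necklace. Place $K$ equal atoms along a closed curve and move each to the position of the next. This is a loop in $\Prob(M)$ of length about $1/K$. A disc of finitely supported measures that fills it must have area at least of order $1/K$, instead of $1/K^2$, because the atoms together go once around the curve. We show that such loops near $\mu$ are governed by the space $Z(\mu)$ of divergence-free fields in $L^2(\mu)$. As a result $\Phi$ induces a linear isomorphism $Z(\mu)\to Z(\Phi(\mu))$ at \emph{every} $\mu$. This isomorphism sends short simple loops in $M$ to multiples of short loops in $N$, and so it recognizes points. The last step is inspired by Whitney's recovery of a graph from its cycles \cite{Whitney}.

Several ingredients have precedents. Green's formula for forms on Wasserstein space was studied by Gangbo, Kim and Pacini \cite{GKP}, and Lemma \ref{lem.stokes} is a variant, for variable weights, of the Stokes theorem for Almgren's multiple valued maps \cite{DLS}. The concave mass $\HM$ below is the one used in branched transport. Counting atoms first and treating their weights afterwards is also the plan of \cite{Len}. Once the weights are known to be preserved, the construction of $T_\mu$ is close to the work of Lavenant and Savar\'e \cite{LS} on transport representations of Lipschitz maps, and it uses an exchange argument of Cavagnari, Savar\'e and Sodini \cite{CSS}. We do not treat other exponents, non-compact manifolds or the circle.

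Section \ref{Section.Preliminaries} collects what we need on atomic measures and on currents. Theorem \ref{teo:A} is proved in Section \ref{Section.Atoms}. In Section \ref{Section.Rigidity} we deduce Theorem \ref{teo:B}, Corollary \ref{cor.main} and Theorem \ref{teo:C}.

\section{Preliminaries.}\label{Section.Preliminaries}

From now on $\Phi:U\to V$ is an $(a,b)$-bi-Lipschitz bijection as in Theorem \ref{teo:A}. Whatever we prove for $\Phi$ also holds for $\Phi^{-1}$. The letter $C$ denotes positive constants that depend only on $M,N,a,b$. When convenient we regard the manifolds as isometrically embedded in some $\R^D$.

\subsection{Wasserstein space.}
We refer to \cite{AGS,Vil} for background. The space $\Prob(M)$ consists of the Borel probability measures on $M$, with the distance
\[
\W(\mu,\nu)=\min_\pi\Big(\int d^2(x,y)\,d\pi(x,y)\Big)^{1/2},
\]
where $\pi$ ranges over the transport plans from $\mu$ to $\nu$. This distance metrizes weak convergence. Finitely supported measures are dense, and so are measures of full support.

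Let $\Delta_k=\{\mu:\#\mu=k\}$ and $\Delta_{\le k}=\{\mu:\#\mu\le k\}$. For $\mu\in\Delta_k$ let $\wt(\mu)$ be the multiset of its $k$ weights.

\begin{Obs}\label{Obs.labels}
Let $\mu=\sum\lambda_i\delta_{x_i}\in\Delta_k$ with $d(x_i,x_j)>4\rho$ for $i\ne j$. A measure in $\Delta_k$ at distance less than $\rho\min\sqrt{\lambda_i}$ from $\mu$ has exactly one atom in each ball $B(x_i,\rho)$, and we label its atoms accordingly. A plan between two such measures $\mu'=\sum\lambda_i'\delta_{x_i'}$ and $\mu''=\sum\lambda_i''\delta_{x_i''}$ pays at least $(2\rho)^2$ for each unit of mass that changes label. Hence
\[
|\lambda_i'-\lambda_i''|\le(2\rho)^{-2}\,\W^2(\mu',\mu'').
\]
Thus atoms and weights vary continuously on $\Delta_k$, and \emph{the weights are constant along any Lipschitz curve in $\Delta_k$}. If $\lambda_i'=\lambda_i''$ for all $i$, then $\W^2(\mu',\mu'')=\sum\lambda_i'\,d^2(x_i',x_i'')$.
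\end{Obs}

\subsection{Cycles.}
By a \emph{current} we mean a finite $TM$-valued measure $J$, acting on $1$-forms. Its total variation is $|J|$ and its mass is $\Mass(J)=|J|(M)$. It is a \emph{cycle} if it vanishes on exact forms. Convergence of currents always means weak convergence with bounded masses.

A Lipschitz curve $\gamma$ has length $|\gamma|$ and defines a current $\cur\gamma$. A \emph{loop} is a closed Lipschitz curve, and simple loops are understood to be non-constant. Every loop satisfies
\begin{equation}\label{eq.isop}
|\langle\cur\gamma,\alpha\rangle|\le C\|\alpha\|_{C^1}|\gamma|^2 .
\end{equation}
For short loops this follows from Stokes' theorem applied to a cone, and for long loops it is trivial. For a small geodesic triangle, coning over the shortest side allows us to replace $|\gamma|^2$ by the product of any two side lengths.

A \emph{rectifiable} current is given by a countably $1$-rectifiable set $S$, an orientation of $S$ and a multiplicity $\theta>0$. A rectifiable cycle with integer multiplicity is \emph{integral}. Integer combinations of loops are examples. We put
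\[
\HM(J)=\int_S\theta^{1/2}\,d\mathcal H^1
\]
if $J$ is rectifiable, and $\HM(J)=\infty$ otherwise. This functional is subadditive, and $\HM(cJ)=|c|^{1/2}\HM(J)$.

\begin{defi}
For $\mu\in\Prob(M)$, let $Z(\mu)$ be the space of cycles of the form $J=v\mu$ with $v\in L^2(\mu;TM)$, normed by $\|J\|_\mu=\|v\|_{L^2(\mu)}$.
\end{defi}

Note that $\Mass(J)\le\|J\|_\mu$. If $J\in Z(\mu)$ and $J'$ is a cycle with $|J'|\le|J|$, then $J'\in Z(\mu)$. We use three known results.

\begin{thm}[{Federer \cite[4.2.25]{Fed}}]\label{teo.federer}
An integral cycle $I$ is a finite or countable sum $\sum\cur{\gamma_i}$ of simple loops with $|I|=\sum|\cur{\gamma_i}|$. In particular $\Mass(I)=\sum|\gamma_i|$.
\end{thm}

If $I\in Z(\mu)$, then each term lies in $Z(\mu)$ and the series converges in $Z(\mu)$, by dominated convergence.

\begin{thm}[{White \cite{White}; Colombo, De Rosa, Marchese, Stuvard \cite[Section 2]{CDMS}}]\label{teo.lsc}
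If cycles $J_i$ converge to $J$, then $\HM(J)\le\liminf\HM(J_i)$.
\end{thm}

The references use flat convergence. For cycles of bounded mass in a compact set it follows from weak convergence \cite[4.2.17]{Fed}.

\begin{thm}[{Superposition principle \cite[Theorem 8.2.1]{AGS}}]\label{teo.super}
If $v\mu\in Z(\mu)$, there is a random absolutely continuous curve $(\xi_t)_{t\in[0,1]}$ in $M$ with $\Law(\xi_t)=\mu$ for all $t$ and $\dot\xi_t=v(\xi_t)$ almost everywhere.
\end{thm}

\begin{lem}\label{lem.circuit}
\begin{enumerate}
\item A cycle $J$ supported on a simple loop $\gamma$ is a multiple of $\cur\gamma$.
\item If $Z(\mu)=\R J$ with $J\ne0$ rectifiable, then $J$ is a multiple of the current of a simple loop.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\Mass(J)=1$. Write $J=v|J|$ with $|v|=1$. We first recall Smirnov's representation \cite{Smi}. Apply Theorem \ref{teo.super} to the measure $|J|$ and extend the random curve to $t\in\R$ by gluing. Average its law over longer and longer intervals of time shifts, and take a limit on the compact space of $1$-Lipschitz curves. This gives a \emph{stationary} random $1$-Lipschitz curve $\xi$ with
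\[
\Law(\xi_t)=|J|,\qquad \E\cur{\xi|_{[0,t]}}=tJ .
\]
Pairing the second identity with $v$ shows that $\dot\xi=v(\xi)$ still holds.

(1) Closing $\xi|_{[0,t]}$ with an arc of $\gamma$ gives a loop in $\gamma$, whose current is an integer multiple of $\cur\gamma$. So $tJ$ lies within mass $|\gamma|$ of $\R\cur\gamma$. Let $t\to\infty$.

(2) Let $J$ be carried by $S$ with multiplicity $\theta$. By the area formula and Fubini's theorem, $\theta(y)=\E\,\#\{t\in[0,1):\xi_t=y\}$ for $\mathcal H^1$-almost every $y\in S$. Fix such a point with $0<\theta(y)<\infty$. With positive probability $\xi$ visits $y$. On this event the visiting times are almost surely discrete, and by Poincar\'e recurrence they are unbounded in both directions. They cut $\xi$ into loops, which we call excursions.

For a Borel set $A$ of loops, let $\mathfrak n(A)$ be the expected number of excursions that start at a time in $[0,1)$ and belong to $A$. Let $E_A$ be the random set of times in $[0,1]$ that lie in an excursion belonging to $A$. By stationarity,
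\[
\int_A\cur e\,d\mathfrak n(e)=\E\cur{\xi|_{E_A}} .
\]
The left side is a cycle and the right side has total variation at most $|J|$. So this current lies in $Z(\mu)=\R J$. It is non-zero when $A$ is the set of all loops, since $\dot\xi=v(\xi)$. As $A$ is arbitrary, $\cur e\in\R J$ for $\mathfrak n$-almost every $e$, and some of these currents are non-zero. Thus $Z(\mu)$ contains a non-zero integral cycle, and by Theorem \ref{teo.federer} it contains a simple loop.
\end{proof}

The restriction of a cycle to a relatively open and closed part of its support is a cycle, and a single point carries no non-zero cycle. So if $\mu$ is supported on finitely many disjoint simple loops and finitely many further points, then $Z(\mu)$ is contained in the span of these loops.

\section{Restricting bi-Lipschitz maps to atomic measures.}\label{Section.Atoms}

\subsection{A rough bound on the number of atoms.}
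We first prove Theorem \ref{teo:A} up to a constant factor.

\begin{prop}\label{prop.rough}
$\#\Phi(\mu)\le C\,\#\mu$ for every $\mu\in U$.
\end{prop}

\begin{proof}
Let $S(\mu,r,\eps)$ be the largest cardinality of an $\eps r$-separated subset of the closed ball of radius $r$ about $\mu$, and put
\[
e_\eps(\mu)=\limsup_{r\to0}\frac{\log S(\mu,r,\eps)}{\log(1/r)} .
\]
Clearly $e_{1/5}(\Phi(\mu))\le e_{a/(5b)}(\mu)$. So it suffices to prove, on any closed manifold, that
\[
e_\eps(\mu)\le C_\eps\,\#\mu\qquad\text{and}\qquad e_{1/5}(\mu)\ge c\,(\#\mu-1),
\]
with $C_\eps$ and $c>0$ independent of $\mu$.

\emph{Upper bound.} Let $\mu=\sum_{i=1}^k\lambda_i\delta_{x_i}$ and $d_i=d(x_i,\cdot)$. Covering dyadic annuli, we find for small $r$ a set $E_i\ni x_i$ of at most $C_\eps\log(1/r)$ points such that every $z$ lies within $\eps\max\{d_i(z),r\}$ of $E_i$. Let $L=\sum\#E_i$.

A measure within $r$ of $\mu$ is a sum $\sum\sigma_i$, where $\sigma_i$ has mass $\lambda_i$ and $\sum\int d_i^2\,d\sigma_i\le r^2$. Project $\sigma_i$ to nearest points of $E_i$. This moves the measure by at most $2\eps r$, and gives masses $m_{i,z}$, $z\in E_i$, with $\sum m_{i,z}d_i^2(z)\le4r^2$. For $z\neq x_i$ round $m_{i,z}d_i^2(z)$ down to a multiple of $\eps^2r^2/L$, returning the excess mass to $x_i$. This moves the measure by at most $\eps r$. The result is described by at most $L$ non-negative integers with sum at most $4L/\eps^2$. Hence $S(\mu,r,7\eps)\le2^{L+4L/\eps^2}$, which gives the upper bound.

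\emph{Lower bound.} Let $2\le k\le\#\mu$ be finite. Bisectors are closed and nowhere dense, so some function $f=d(x_0,\cdot)$ takes at least $k$ values on $\supp\mu$. Let $F:(0,1)\to[0,\infty)$ be the quantile function of $f_\#\mu$. Given a non-decreasing $\tilde F$ with $0\le\tilde F\le F$, we can move mass along geodesics towards $x_0$ to get a measure within $\|F-\tilde F\|_2$ of $\mu$ whose image under $f$ has quantile function $\tilde F$. Since $f$ is $1$-Lipschitz, two such measures are at least as far apart as the corresponding functions are in $L^2(0,1)$.

The measure $dF$ on $(0,1)$ has at least $k-1$ points in its support, and it has positive lower density $dF$-almost everywhere. So there are distinct $u_1,\dots,u_{k-1}\in(0,1)$ and $c_0>0$ with $dF([u_i-t,u_i+t])\ge c_0t$ for all small $t$. Let $p_{i,t}$ be the normalized restriction of $dF$ to this interval. For small $\delta$, and for each power $t$ of $1/100$ in $[\delta^{1/2},\delta^{1/4}]$, define
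\[
G_{i,t}(u)=\delta t^{-1/2}\,p_{i,t}((0,u])\ \text{ if }u<u_i+3t,\qquad G_{i,t}(u)=0\ \text{ otherwise.}
\]
The number $L$ of these functions is comparable to $(k-1)\log(1/\delta)$. We have $dG_{i,t}\le c_0^{-1}\delta t^{-3/2}dF$, and the sum of these coefficients tends to $0$ with $\delta$. So subtracting from $F$ the sum of any subfamily leaves a non-decreasing function. It equals $F$ near $0$, so it lies between $0$ and $F$.

Functions with different $i$ have disjoint supports. Also $2\delta^2\le\|G_{i,t}\|_2^2\le4\delta^2$, and $0\le\langle G_{i,t},G_{i,t'}\rangle\le4\delta^2\sqrt{t'/t}$ for $t'<t$. So the off-diagonal entries in a row of the Gram matrix add up to less than $\delta^2$, and its eigenvalues lie in $[\delta^2,5\delta^2]$. A greedy choice gives $e^{c'L}$ subfamilies, with $c'>0$ absolute, any two of which differ in at least $L/4$ members. The corresponding measures lie within $r=\delta\sqrt{5L}$ of $\mu$ and are $r/5$-separated. Let $\delta\to0$.
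\end{proof}

\subsection{The current of a curve of atomic measures.}

\begin{defi}
A map from a compact interval or a square to $\Prob(M)$ is \emph{tame} if it is Lipschitz and takes values in some $\Delta_{\le K}$.
\end{defi}

By Proposition \ref{prop.rough}, $\Phi$ sends tame maps to tame maps. A \emph{finite random curve} is a random Lipschitz curve $\xi$ in $M$ with finitely many possible trajectories. Its \emph{length} is $\int(\E|\dot\xi_s|^2)^{1/2}ds$. Its \emph{law} $s\mapsto\Law(\xi_s)$ is a tame curve of no greater length.

\begin{lem}\label{lem.current}
To each tame curve $\sigma$ one can attach a current $\J(\sigma)$, independent of the parametrization, additive under concatenation and odd under reversal, with the following properties.
\begin{enumerate}
\item If $\sigma$ is the law of a finite random curve $\xi$, then $\J(\sigma)=\E\cur\xi$.
\item $|\langle\J(\sigma),\alpha\rangle|\le|\sigma|\,\sup_s\|\alpha\|_{L^2(\sigma_s)}$.
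\item If $\sigma$ is a closed curve in $\Delta_{\le K}$, then $\J(\sigma)$ is a cycle and
\[
\HM(\J(\sigma))\le\sqrt{2K}\,|\sigma|,\qquad|\langle\J(\sigma),\alpha\rangle|\le CK\|\alpha\|_{C^1}|\sigma|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider finitely many curves $\gamma_e$ with weights $m_e>0$ such that $\sum m_e\delta_{\gamma_e(0)}=\sum m_e\delta_{\gamma_e(1)}$, and suppose this measure has at most $k$ atoms. The curves form a circulation on a directed graph with at most $k$ vertices. It is a positive combination of directed cycles with at most $k$ edges each. Applying \eqref{eq.isop} and Cauchy--Schwarz to each of these cycles gives
\begin{equation}\label{eq.circ}
\Big|\sum m_e\langle\cur{\gamma_e},\alpha\rangle\Big|\le Ck\|\alpha\|_{C^1}\sum m_e|\gamma_e|^2 .
\end{equation}

For $\mu,\nu\in\Delta_{\le K}$ choose an optimal plan $\pi$ with at most $2K$ atoms, for instance an optimal vertex of the polytope of plans. Put $A(\mu,\nu)=\sum\pi(x,y)\cur{x,y}$, where $\cur{x,y}$ is the current of a minimizing geodesic from $x$ to $y$. This current has boundary $\nu-\mu$ and mass at most $\W(\mu,\nu)$. By Cauchy--Schwarz, $\HM(A(\mu,\nu))\le\sqrt{2K}\,\W(\mu,\nu)$.

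Parametrize $\sigma$ by arclength and consider the sums $\sum\langle A(\sigma_{s_i},\sigma_{s_{i+1}}),\alpha\rangle$ over partitions. By \eqref{eq.circ}, deleting the point $s_i$ changes the sum by at most $CK\|\alpha\|_{C^1}(s_{i+1}-s_{i-1})^2$. Among $n$ interior points of a partition of an interval of length $l$, one has $s_{i+1}-s_{i-1}\le2l/n$. Deleting such points one at a time, we see that the sum over this interval differs from the single term given by its endpoints by at most $CK\|\alpha\|_{C^1}l^2$. Hence the sums converge as the mesh tends to zero, and we let $\J(\sigma)$ be their limit.

By \eqref{eq.circ} the limit does not depend on the chosen plans and geodesics. Property (1) follows by applying \eqref{eq.circ} to the trajectories of $\xi|_{[s_i,s_{i+1}]}$ together with the reversed geodesics. Properties (2) and (3) pass to the limit from the sums, using Theorem \ref{teo.lsc} for $\HM$.
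\end{proof}

The constant in the next estimate does not depend on the number of atoms. This is what lets us see necklaces.

\begin{lem}\label{lem.stokes}
Let $\Theta:[0,1]^2\to\Prob(M)$ be tame, $l_1$-Lipschitz in the first variable and $l_2$-Lipschitz in the second. Then its boundary curve satisfies
\[
|\langle\J(\partial\Theta),\alpha\rangle|\le C\|\alpha\|_{C^1}\,l_1l_2 .
\]
\end{lem}

\begin{proof}
For a dyadic square $Q$ put $F(Q)=\langle\J(\Theta|_{\partial Q}),\alpha\rangle$. This function is additive, and $F(Q)=O(|Q|)$ by Lemma \ref{lem.current}(3). By martingale convergence $F(Q)=\int_Qg$, where $g(z)=\lim F(Q)/|Q|$ for almost every $z$, as $Q\ni z$ shrinks. So it suffices to bound this limit at a point $z$ that belongs to, and is a density point of, one of the sets $S=\Theta^{-1}(\Delta_k)$. Below, the implied constants may depend on $\Theta$, $z$ and $\alpha$.

Write $\Theta(z)=\sum\lambda_i\delta_{x_i}$ and let $Q\ni z$ have small side $r$. For $z'\in S$ within $2r$ of $z$, label the atoms $x_i(z')$ of $\Theta(z')$ as in Observation \ref{Obs.labels}. Their weights are $\lambda_i+O(r^2)$. For two such points $z',z''$, an optimal plan moves mass $O(|z'-z''|^2)$ between different labels. So it moves mass $\lambda_i+O(r^2)$ from $x_i(z')$ to $x_i(z'')$. It follows that
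\begin{gather}
\sum\lambda_i\,d^2(x_i(z'),x_i(z''))\le2\,\W^2(\Theta(z'),\Theta(z'')),\label{eq.st1}\\
\Mass\Big(A(\Theta(z'),\Theta(z''))-\sum\lambda_i\cur{x_i(z'),x_i(z'')}\Big)=O(|z'-z''|^2+r^3).\label{eq.st2}
\end{gather}

Fix $n$ and divide $Q$ into $n^2$ equal squares. As $r\to0$ we can move every vertex of this grid by $o(r)$ into $S$. Join consecutive boundary vertices by segments. By Lemma \ref{lem.current}(3) and its proof, replacing each of the $4n$ boundary edges first by the new segment, and then by the corresponding current $A$, costs $O(r^2/n^2)$. Here the segments that join old vertices to new ones cancel in the sum. With \eqref{eq.st2} we get
\[
F(Q)=\sum\lambda_i\langle\cur{P_i},\alpha\rangle+O(r^2/n)+o(r^2),
\]
where $P_i$ is the geodesic polygon through the values of $x_i$ at the boundary vertices.

The grid cuts $P_i$ into $2n^2$ small geodesic triangles, each with one side from a horizontal edge and one from a vertical edge. The remark after \eqref{eq.isop}, Cauchy--Schwarz and \eqref{eq.st1} bound the last sum by
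\[
C\|\alpha\|_{C^1}\,n^2\,(l_1r/n+o(r))(l_2r/n+o(r)).
\]
Divide by $r^2$, let $r\to0$, and then let $n\to\infty$.
\end{proof}

\subsection{The induced map on cycles.}
Fix a smooth $1$-form $\alpha$ on $N$ with $\|\alpha\|_{C^1}\le1$. For a tame curve $\sigma$ in $U$ put
\[
\omega(\sigma)=\langle\J(\Phi\circ\sigma),\alpha\rangle .
\]
For a finite random curve $\xi$ we write $\omega(\xi)$ for the value of $\omega$ on its law. Proposition \ref{prop.rough} and the last two lemmas give
\begin{align}
|\omega(\sigma)|&\le C|\sigma|,\label{eq.c1}\\
|\omega(\sigma)|&\le CK|\sigma|^2\quad\text{for closed }\sigma\text{ in }\Delta_{\le K},\label{eq.c2}\\
|\omega(\partial\Theta)|&\le Cl_1l_2\quad\text{for }\Theta\text{ as in Lemma \ref{lem.stokes}, with values in }U.\label{eq.c3}
\end{align}
We will show that on short closed curves $\omega(\sigma)$ depends, to first order, only on $\J(\sigma)$. We begin with curves along which every particle returns to its own starting point.

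\begin{lem}\label{lem.closed}
There is $C$ with the following property. Let $\xi$ be a finite random curve of length at most $h\le1/C$ with $\xi_0=\xi_1$ almost surely. If $U$ contains the ball of radius $C\sqrt h$ about $\Law(\xi_0)$, then $|\omega(\xi)|\le Ch^{3/2}$.
\end{lem}

\begin{proof}
Reparametrize so that $\E|\dot\xi_s|^2\le h^2$. Contract every trajectory shorter than half the injectivity radius by the homotopy $\exp_{\xi_0}(u\exp_{\xi_0}^{-1}\xi_s)$. By \eqref{eq.c3} this changes $\omega$ by at most $Ch^2$. The law is now $\beta+\rho_s$, where $\beta$ is constant and $\rho_s$ comes from the remaining trajectories. By Chebyshev's inequality $\rho_s$ has mass $m\le Ch^2$.

Let $k=\lfloor1/h\rfloor$, so that $km\le Ch<1$, and let $\beta'$ be the multiple of $\beta$ with mass $1-km$. Consider the closed curves
\[
\sigma^i_s=\beta'+(k-i)\rho_0+i\rho_s,\qquad1\le i\le k .
\]
Moving $\beta$ to $\beta'+(k-1)\rho_0$ along a finite family of geodesics takes length at most $C\sqrt{km}\le C\sqrt h$. So \eqref{eq.c3} gives $|\omega(\xi)-\omega(\sigma^1)|\le Ch^{3/2}$.

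Next apply \eqref{eq.c3} to $(s,u)\mapsto\beta'+(k-i-1)\rho_0+i\rho_s+\rho_{su}$. The four sides are $\sigma^i$, $\sigma^1$, $\sigma^{i+1}$ and a constant curve, so
\[
|\omega(\sigma^{i+1})-\omega(\sigma^i)-\omega(\sigma^1)|\le C\sqrt k\,h^2 .
\]
Sum over $i$ and use \eqref{eq.c1} with $|\sigma^k|\le\sqrt k\,h$. We get $|\omega(\sigma^1)|\le Ch/\sqrt k+C\sqrt k\,h^2\le Ch^{3/2}$. All the measures used lie within $C\sqrt h$ of $\Law(\xi_0)$.
\end{proof}

\begin{defi}
Let $\sigma_j$ be closed tame curves and let $h_j>0$. The sequence $(\sigma_j,h_j)$ \emph{represents} the current $J$ at $\mu$ if $\sigma_j\to\mu$ uniformly, $h_j\to0$, $|\sigma_j|=O(h_j)$ and $\J(\sigma_j)/h_j\to J$.
\end{defi}

In that case Lemma \ref{lem.current}(2) shows that
\begin{equation}\label{eq.energy}
J\in Z(\mu)\qquad\text{and}\qquad\|J\|_\mu\le\liminf|\sigma_j|/h_j .
\end{equation}

\begin{lem}\label{lem.vanishing}
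If $(\sigma_j,h_j)$ represents $0$ at $\mu\in U$, then $\omega(\sigma_j)/h_j\to0$.
\end{lem}

\begin{proof}
We may assume that $|\sigma_j|\le h_j$ and that $\omega(\sigma_j)/h_j$ has a limit $w$. By \eqref{eq.c2} and Lemma \ref{lem.current}(3) we may also replace $\sigma_j$ by a sufficiently fine inscribed geodesic polygon, built from the plans used in the proof of that lemma.

\emph{Step 1: a plan with small drift.} Run through $\sigma_j$ periodically, with period $h_j$ and speed at most $1$. Gluing the optimal plans, we realize this as the law of a finite random curve $(\xi^j_s)_{s\in[0,1]}$ with $\E|\dot\xi^j_s|^2\le1$. For $0\le s<s+t\le1$ we have, as $j\to\infty$,
\begin{equation}\label{eq.limits}
\omega(\xi^j|_{[s,s+t]})\to tw,\qquad\E\cur{\xi^j|_{[s,s+t]}}\to0 .
\end{equation}
Along a subsequence the joint laws at rational times converge. Since the curves $\xi^j$ are $1$-Lipschitz in $L^2$, all finite-dimensional distributions then converge to those of a process $(\xi_s)$ with $\Law(\xi_s)=\mu$ and $\E\,d^2(\xi_s,\xi_{s+t})\le t^2$.

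Regard $M$ as a subset of $\R^D$ and let $f$ be a smooth function on $M$. Testing the second limit in \eqref{eq.limits} on the forms $f\,dx^i$ gives
\[
\big|\E\big(f(\xi_s)(\xi_{s+t}-\xi_s)\big)\big|\le\Lip(f)\,t^2 .
\]
The curve $s\mapsto\xi_s$ is Lipschitz in a Hilbert space, so it is differentiable at some $s\in(0,1)$, which we now fix. The last inequality gives $\E(\dot\xi_s\mid\xi_s)=0$. Therefore
\begin{equation}\label{eq.drift}
\big\|\E(\xi_{s+t}-\xi_s\mid\xi_s)\big\|_{L^2}=o(t)\qquad\text{as }t\to0 .
\end{equation}

\emph{Step 2: iterating the plan.} Fix $k\in\mathbb N$ and let $t$ be small. Both marginals of $\Law(\xi_s,\xi_{s+t})$ equal $\mu$. So there is a Markov chain $\zeta_0,\dots,\zeta_k$ in which every consecutive pair has this law. By \eqref{eq.drift} each increment is a martingale difference of $L^2$ norm at most $t$ plus a term of norm $o(t)$. Hence $\|\zeta_k-\zeta_0\|_{L^2}\le\sqrt k\,t+o(t)$.

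Choose finitely valued $\zeta_i'$ with $d(\zeta_i,\zeta_i')\le t^2$, and let $\eta^i$ be a finite random minimizing geodesic from $\zeta_i'$ to $\zeta_{i+1}'$. For large $j$ we can couple $\eta^i$ with $\xi^j|_{[s,s+t]}$ so that their pairs of endpoints are $2t^2$-close in $L^2$. Joining corresponding endpoints by geodesics gives a finite random curve of length $O(t)$ with closed trajectories. Lemma \ref{lem.closed}, \eqref{eq.c1} and \eqref{eq.limits} give
\[
\omega(\eta^i)=tw+O(t^{3/2}).
\]
Now close the concatenation of $\eta^0,\dots,\eta^{k-1}$ with a minimizing geodesic from $\zeta_k'$ to $\zeta_0'$. This last piece has length at most $C\sqrt k\,t+o(t)$. Lemma \ref{lem.closed} and \eqref{eq.c1} give $kt|w|\le C\sqrt k\,t+o(t)$. Letting $t\to0$ we get $|w|\le C/\sqrt k$ for every $k$, so $w=0$.
\end{proof}

\begin{prop}\label{prop.B}
For each $\mu\in U$ there is a linear isomorphism $B_\mu:Z(\mu)\to Z(\Phi(\mu))$ with the following properties.
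\begin{enumerate}
\item If $(\sigma_j,h_j)$ represents $J$ at $\mu$, then $(\Phi\circ\sigma_j,h_j)$ represents $B_\mu J$ at $\Phi(\mu)$.
\item $B_\mu^{-1}$ is the map attached to $\Phi^{-1}$, and $a\|J\|_\mu\le\|B_\mu J\|_{\Phi(\mu)}\le b\|J\|_\mu$.
\item Let $\mu_i\to\mu$ in $U$. If $J\in Z(\mu_i)$ for all $i$ and $\sup_i\|J\|_{\mu_i}<\infty$, then $J\in Z(\mu)$ and $B_{\mu_i}J\to B_\mu J$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $J\in Z(\mu)$ and take $\xi$ from Theorem \ref{teo.super}. For $h>0$ let $q:M\to M$ be a finitely valued Borel map that moves points by at most $h^2$. The law $\sigma$ of a finite random minimizing geodesic from $q(\xi_0)$ to $q(\xi_h)$ is a closed tame curve of length at most $h\|J\|_\mu+2h^2$. By \eqref{eq.isop}, $\J(\sigma)=hJ+O(h^2)$ on each smooth form. So $J$ has a representing sequence with
\begin{equation}\label{eq.recovery}
\limsup|\sigma_j|/h_j\le\|J\|_\mu .
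\end{equation}

Suppose that finitely many sequences $(\sigma^i_j,h^i_j)$ represent currents $J^i$ at $\mu$, with $\sum_iJ^i=0$. Choose $t_j\to0$ so slowly that the $h_j^i$ and the distances between the base points of the $\sigma_j^i$ are $o(t_j)$. Form one closed tame curve that runs $\lfloor t_j/h_j^i\rfloor$ times through each $\sigma_j^i$, and travels back and forth along tame geodesics between the base points. Together with $t_j$, these curves represent $0$. Lemma \ref{lem.vanishing}, applied to every $\alpha$, gives
\[
\sum_i\J(\Phi\circ\sigma_j^i)/h_j^i\to0 .
\]

The currents $\J(\Phi\circ\sigma_j)/h_j$ have bounded mass. Apply the last statement to two representing sequences of $J$, or to two subsequences of one, with one of them reversed. It shows that these currents converge to a limit $B_\mu J$ that depends only on $J$. Using three sequences shows that $B_\mu$ is additive, and rescaling $h_j$ shows that it is homogeneous. This proves (1). Part (2) follows from (1), \eqref{eq.energy} and \eqref{eq.recovery}, applied to $\Phi$ and to $\Phi^{-1}$.

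For (3), take for each $i$ a sequence that represents $J$ at $\mu_i$ and satisfies \eqref{eq.recovery}. Weak convergence is metrizable on sets of bounded mass. So a diagonal sequence $(\sigma_i,h_i)$ represents $J$ at $\mu$ and satisfies $\J(\Phi\circ\sigma_i)/h_i-B_{\mu_i}J\to0$. Now use \eqref{eq.energy} and (1).
\end{proof}

\begin{Obs}\label{Obs.thicken}
We will often need loops that are not in $Z(\mu)$. Given finitely many Lipschitz curves, let $\ell$ be their normalized length measure and put $\mu_\eps=(1-\eps)\mu+\eps\ell$. For small $\eps$ this measure lies in $U$. The space $Z(\mu_\eps)$ contains $Z(\mu)$, and also every loop made of finitely many arcs of the given curves and of simple loops in $Z(\mu)$. By Proposition \ref{prop.B}(3), $B_{\mu_\eps}J\to B_\mu J$ for all $J\in Z(\mu)$. We call this \emph{thickening} $\mu$ along the curves.
\end{Obs}

\subsection{Images of loops.}
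All constants in this subsection are independent of $\mu\in U$.

\begin{lem}\label{lem.necklace}
There is a constant $C_1$ such that $\HM(B_\mu I)\le C_1\Mass(I)$ for every integral cycle $I\in Z(\mu)$. Moreover, every loop $\gamma$ with $\cur\gamma\in Z(\mu)$ satisfies
\[
|\langle B_\mu\cur\gamma,\alpha\rangle|\le C\|\alpha\|_{C^1}|\gamma| .
\]
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq.necklace}
\HM(B_\mu\cur\gamma)\le C|\gamma|,\qquad|\langle B_\mu\cur\gamma,\alpha\rangle|\le C\|\alpha\|_{C^1}|\gamma|^2 .
\end{equation}
Let $\gamma:[0,1]\to M$ have constant speed and normalized length measure $\ell$. By thickening and Theorem \ref{teo.lsc} we may assume $\mu=\beta+\eps\ell$ with $\beta\ge0$ and $\eps>0$. Choose $\beta_K\to\beta$ with the same mass and at most $K$ atoms, and consider the necklaces
\[
\sigma_K(s)=\beta_K+\frac\eps K\sum_{i=0}^{K-1}\delta_{\gamma((i+s)/K)},\qquad s\in[0,1].
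\]
With $h_K=\eps/K$ we have $\J(\sigma_K)=h_K\cur\gamma$ and $K|\sigma_K|^2\le h_K|\gamma|^2$. So $(\sigma_K,h_K)$ represents $\cur\gamma$ at $\mu$. By Proposition \ref{prop.rough} the curve $\Phi\circ\sigma_K$ lies in $\Delta_{\le CK}$. Lemma \ref{lem.current}(3) shows that $\J(\Phi\circ\sigma_K)/h_K$ satisfies both bounds in \eqref{eq.necklace}, and they pass to the limit.

The first assertion now follows from Theorems \ref{teo.federer} and \ref{teo.lsc}. The second follows from \eqref{eq.necklace} if $|\gamma|\le1$. Otherwise cut $\gamma$ into $\lceil|\gamma|\rceil$ arcs of length at most $1$, join the cutting points to one base point by minimizing geodesics, and thicken along all these curves. Then $\cur\gamma$ is a sum of $\lceil|\gamma|\rceil$ loops of length at most $1+2\Diam M$, and \eqref{eq.necklace} applies to each.
\end{proof}

We choose $C_1$ so that it works for $\Phi^{-1}$ as well.

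\begin{lem}\label{lem.simple}
Let $\gamma$ be a simple loop with $\cur\gamma\in Z(\mu)$. Then there are $c>0$ and a loop $\gamma'$ in $N$ such that
\begin{equation}\label{eq.rep}
B_\mu\cur\gamma=c\,\cur{\gamma'},\qquad\sqrt c\,|\gamma'|\le C_1|\gamma| .
\end{equation}
Every such pair also satisfies
\begin{equation}\label{eq.rep2}
|\gamma|\le C_1\sqrt c\;\Mass(\cur{\gamma'})\le C_1\sqrt c\,|\gamma'| .
\end{equation}
\end{lem}

\begin{proof}
We first note that \eqref{eq.rep} is stable under limits. Suppose that $J_i=c_i\cur{\gamma_i'}$ converges to $J\neq0$ and that $\sqrt{c_i}\,|\gamma_i'|\le L$. Since $\Mass(J_i)\le L\sqrt{c_i}$, the $c_i$ stay away from $0$. By \eqref{eq.isop} and Theorem \ref{teo.federer} we have $|\langle J_i,\alpha\rangle|\le C\|\alpha\|_{C^1}\Mass(J_i)^2/c_i$, so the $c_i$ are bounded. By Arzel\`a--Ascoli, along a subsequence $c_i\to c>0$ and $J=c\cur{\gamma'}$ for a loop with $\sqrt c\,|\gamma'|\le L$.

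Now keep the restriction of $\mu$ to $\gamma$, and approximate the rest of $\mu$ by finitely supported measures in $M\setminus\gamma$. This gives $\mu_i\to\mu$ with $\|\cur\gamma\|_{\mu_i}=\|\cur\gamma\|_\mu$ and $Z(\mu_i)=\R\cur\gamma$. So $Z(\Phi(\mu_i))$ is spanned by $B_{\mu_i}\cur\gamma$, and $\HM(B_{\mu_i}\cur\gamma)\le C_1|\gamma|$. By Lemma \ref{lem.circuit}(2), $B_{\mu_i}\cur\gamma=c_i\cur{\gamma_i'}$ with $\gamma_i'$ simple. Thus $\sqrt{c_i}\,|\gamma_i'|\le C_1|\gamma|$, and Proposition \ref{prop.B}(3) gives \eqref{eq.rep}.

Finally $|\gamma|=\HM(\cur\gamma)=\sqrt c\;\HM(B_\mu^{-1}\cur{\gamma'})$, so \eqref{eq.rep2} follows from Lemma \ref{lem.necklace} for $\Phi^{-1}$.
\end{proof}

This still allows a short loop to become a long loop with a small coefficient. We exclude that by comparison with a loop of fixed size.

\begin{lem}\label{lem.short}
There are $r_1>0$ and $C$ such that, if $|\gamma|\le r_1$ in Lemma \ref{lem.simple}, one can take $c\ge1/C$. Consequently $|\gamma'|\le C|\gamma|$.
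\end{lem}

\begin{proof}
Take normal coordinates at a point of $\gamma$. In them, draw a Euclidean circle $\Gamma$ through two distinct points of $\gamma$, with radius one tenth of the injectivity radius of $M$. If $r_1$ is small, one component $\tau$ of $\Gamma\setminus\gamma$ covers all of $\Gamma$ except an arc of length at most $C|\gamma|$, and $|\tau|\ge|\gamma|$. The endpoints of $\tau$ are distinct and cut $\gamma$ into two arcs. Let $\gamma_1$ be $\tau$ together with the shorter arc, let $\gamma_2=\gamma$, and let $\gamma_3$ be $\tau$ together with the other arc. These are simple loops, and we orient $\tau$ so that $\cur{\gamma_3}=\cur{\gamma_1}+\cur{\gamma_2}$.

By thickening along $\tau$ and the stability noted in the last proof, we may assume that all three loops lie in $Z(\mu)$. Write $B_\mu\cur{\gamma_i}=c_i\cur{\gamma_i'}$ as in \eqref{eq.rep}.

\emph{Step 1: $c_3\ge1/C$.} There is a form $\alpha$ on $M$ with $\|\alpha\|_{C^1}\le C$ and integral $2$ over $\Gamma$. For small $r_1$, Lemma \ref{lem.necklace} for $\Phi^{-1}$ and \eqref{eq.rep} give
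\[
1\le|\langle\cur{\gamma_3},\alpha\rangle|=c_3|\langle B_\mu^{-1}\cur{\gamma_3'},\alpha\rangle|\le Cc_3|\gamma_3'|\le C\sqrt{c_3}.
\]

\emph{Step 2: if $I=s\cur{\gamma_1'}+t\cur{\gamma_2'}$ is integral and $(s,t)\ne(0,0)$, then $\max\{|s|,|t|\}\ge\eps_0:=(2C_1^2)^{-2}$.} We have $B_\mu^{-1}I=(s/c_1)\cur{\gamma_1}+(t/c_2)\cur{\gamma_2}$. The common arc of $\gamma_1$ and $\gamma_2$ takes up at most half of each loop. So by \eqref{eq.rep},
\[
\HM(B_\mu^{-1}I)\ge\frac12\Big(\Big|\frac s{c_1}\Big|^{1/2}|\gamma_1|+\Big|\frac t{c_2}\Big|^{1/2}|\gamma_2|\Big)\ge\frac{|s|^{1/2}|\gamma_1'|+|t|^{1/2}|\gamma_2'|}{2C_1}.
\]
On the other hand Lemma \ref{lem.necklace} gives $\HM(B_\mu^{-1}I)\le C_1(|s||\gamma_1'|+|t||\gamma_2'|)$. The two bounds are incompatible if $|s|,|t|<\eps_0$.

\emph{Step 3.} Fix an integer $Q>1/\eps_0$. By Dirichlet's approximation theorem there are integers $1\le q\le Q$ and $q'$ with $|qc_1/c_3-q'|<\eps_0$. The cycle
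\[
q\cur{\gamma_3'}-q'\cur{\gamma_1'}=\Big(\frac{qc_1}{c_3}-q'\Big)\cur{\gamma_1'}+\frac{qc_2}{c_3}\cur{\gamma_2'}
\]
is integral. Step 2 forces $qc_2/c_3\ge\eps_0$. By Step 1, $c_2\ge\eps_0c_3/Q\ge1/C$.
\end{proof}

\begin{lem}\label{lem.near}
There are $r_2>0$ and $C$ with the following property. Let $\gamma$ and $\eta$ be simple loops in $Z(\mu)$ whose lengths and mutual distance are at most $r\le r_2$. Then
\[
\Diam\big(\supp B_\mu\cur\gamma\cup\supp B_\mu\cur\eta\big)\le Cr .
\]
\end{lem}

\begin{proof}
The conclusion survives weak limits, so we may thicken freely. All the supports below are non-empty because $B_\mu$ is injective. If $\gamma$ and $\eta$ meet, we compare each of them with a third small loop nearby that is disjoint from both. So assume that they are disjoint.

Since $\dim M\ge2$, there are two disjoint arcs of length at most $Cr$ from $\gamma$ to $\eta$. Passing to subarcs, we may assume that they meet these loops only at their endpoints. Together with one arc of $\gamma$ and one arc of $\eta$, they form a simple loop $\zeta$ of length at most $Cr$. For a suitable sign, $\cur\zeta\pm\cur\gamma$ is also the current of a simple loop of length at most $Cr$.

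By Lemma \ref{lem.short}, the supports of $B_\mu\cur\zeta$, $B_\mu\cur\gamma$ and $B_\mu(\cur\zeta\pm\cur\gamma)$ each have diameter at most $Cr$. Either the first two meet, or their union is the third. In both cases their union has diameter at most $Cr$. The same argument applies to $\zeta$ and $\eta$.
\end{proof}

We can now count atoms exactly.

\begin{proof}[Proof of Theorem \ref{teo:A}]
By Proposition \ref{prop.rough} for $\Phi$ and $\Phi^{-1}$, the measures $\mu$ and $\nu=\Phi(\mu)$ either both have finite support or both have infinite support. By symmetry it suffices to exclude that $\nu=\sum_{j=1}^l\lambda_j\delta_{y_j}\in\Delta_l$ while $\#\mu<l$.

For small $\rho$, replace each atom $\lambda_j\delta_{y_j}$ by the uniform measure of mass $\lambda_j$ on a simple loop $\eta_j$ of length $\rho$ through $y_j$. Call the result $\nu_\rho$, and put $\mu_\rho=\Phi^{-1}(\nu_\rho)$ and $B=B_{\mu_\rho}$. Then $\W(\mu_\rho,\mu)\le\rho/a$. The currents $\cur{\eta_j}$ form a basis of $Z(\nu_\rho)$, and $\|\cur{\eta_j}\|_{\nu_\rho}=\rho/\sqrt{\lambda_j}$.

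Lemma \ref{lem.short} for $\Phi^{-1}$ gives $J_j:=B^{-1}\cur{\eta_j}=c_j\cur{\gamma_j}$, where $c_j\ge1/C$ and $\gamma_j$ is a loop in $M$ of length at most $C\rho$. By \eqref{eq.rep2}, $\Mass(J_j)\ge\sqrt{c_j}\,\rho/C_1\ge\rho/C$. On the other hand,
\[
\Mass(J_j)\le\mu_\rho(\gamma_j)^{1/2}\,\|J_j\|_{\mu_\rho}\le\mu_\rho(\gamma_j)^{1/2}\frac{\rho}{a\sqrt{\lambda_j}} .
\]
Hence $\mu_\rho(\gamma_j)\ge\lambda_j/C$. Since $\W(\mu_\rho,\mu)=O(\rho)$, the loop $\gamma_j$ lies within $O(\rho)$ of an atom of $\mu$.

Decompose $\cur{\gamma_j}$ into simple loops by Theorem \ref{teo.federer}. Their images under $B$ add up to $\cur{\eta_j}/c_j$. So for one of them, say $\gamma_j^*$, the coefficient of $\cur{\eta_j}$ in $B\cur{\gamma_j^*}$ is non-zero. Thus $y_j\in\supp B\cur{\gamma_j^*}$.

Because $\#\mu<l$, two loops $\gamma_i^*$ and $\gamma_j^*$ with $i\neq j$ lie within $O(\rho)$ of the same atom of $\mu$. Lemma \ref{lem.near} gives $d(y_i,y_j)=O(\rho)$, which is false for small $\rho$.
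\end{proof}

\section{Bi-Lipschitz rigidity.}\label{Section.Rigidity}

By Theorem \ref{teo:A}, $\Phi$ is a homeomorphism from $U\cap\Delta_k$ onto $V\cap\Delta_k$ for every $k$. We show next that it preserves weights, and then we build the maps $T_\mu$.

\subsection{Weights are preserved.}
A \emph{refinement} of $\mu=\sum\lambda_i\delta_{x_i}\in\Delta_k$ is a tuple $\tau=(\tau_1,\dots,\tau_k)$, where $\tau_i$ is a finite multiset of positive numbers with sum $\lambda_i$. Its \emph{rank} is the total number of entries minus $k$. We write $\tau\preceq\tilde\tau$ if each $\tau_i$ is obtained by grouping and adding the entries of $\tilde\tau_i$.

For small $\rho$, let $L_\rho(\tau)$ be the set of measures obtained by placing the masses in each $\tau_i$ at distinct points of $B(x_i,\rho)$. These sets lie within $\rho$ of $\mu$, and they are disjoint for different $\tau$. Since the dimension is at least two, any two points of $L_\rho(\tau)$ are joined by a Lipschitz curve in $L_\rho(\tau)$. Finally, the closure of $L_\rho(\tilde\tau)$ contains $L_\rho(\tau)$ if $\tau\preceq\tilde\tau$, and is disjoint from it otherwise.

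\begin{lem}\label{lem.refine}
Let $\mu\in U\cap\Delta_k$. There is a rank-preserving order isomorphism $\Phi_*$ from the refinements of $\mu$ to those of $\Phi(\mu)$ with the following property. Given $\tau$ and a small $\rho'$, we have $\Phi(L_\rho(\tau))\subset L_{\rho'}(\Phi_*\tau)$ for all small $\rho$.
\end{lem}

\begin{proof}
By Theorem \ref{teo:A} and Observation \ref{Obs.labels}, $\wt$ is constant on $\Phi(L_\rho(\tau))$. These sets are nested, so the constant does not depend on $\rho$. They shrink to $\Phi(\mu)=\sum\lambda_j'\delta_{y_j}$ as $\rho\to0$. So for small $\rho$ all atoms of their members lie in the balls $B(y_j,\rho')$.

By connectedness, the multiset $\tau_j'$ of weights found in $B(y_j,\rho')$ is the same for all members. Letting $\rho\to0$ shows that its sum is $\lambda_j'$. This defines $\Phi_*\tau=\tau'$, of the same rank as $\tau$. The description of the closures shows that $\Phi_*$ preserves $\preceq$. The same construction for $\Phi^{-1}$ gives the inverse map.
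\end{proof}

Call a finitely supported measure \emph{generic} if its weights are pairwise distinct. The set $G_k$ of $\mu\in U\cap\Delta_k$ such that both $\mu$ and $\Phi(\mu)$ are generic is open and dense in $U\cap\Delta_k$. For $0<t\le\lambda_i/2$, let $[i,t]$ be the refinement of rank one that splits $\lambda_i$ into $t$ and $\lambda_i-t$.

\begin{lem}\label{lem.linear}
Let $\mu\in G_k$. The weights $\lambda_i'$ of $\Phi(\mu)$ can be numbered so that $\Phi_*[i,t]=[i,\theta_it]$ for all $i$ and $t$, where $\theta_i=\lambda_i'/\lambda_i$.
\end{lem}

\begin{proof}
Fix $z\ne x_i$ close to $x_i$. The multiset of all entries of $\Phi_*[i,t]$ is $\wt\Phi(\mu+t\delta_z-t\delta_{x_i})$, which is continuous in $t$. Since $\Phi(\mu)$ is generic, a refinement $[j,t']$ is determined by its multiset of entries, because $\lambda_j'$ is the only weight of $\Phi(\mu)$ missing from it. The map from $[j,t']$ to this multiset of positive numbers is continuous, injective and proper, so it is an embedding. Hence $\Phi_*$ is continuous in rank one, and so is its inverse. It is therefore a homeomorphism $\bigsqcup(0,\lambda_i/2]\to\bigsqcup(0,\lambda_j'/2]$. After renumbering, $\Phi_*[i,t]=[i,g_i(t)]$ for increasing homeomorphisms $g_i:(0,\lambda_i/2]\to(0,\lambda_i'/2]$.

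Let $0<s<t$ with $s+t<\lambda_i/2$, and let $\tau$ split $\lambda_i$ into $s$, $t$ and $\lambda_i-s-t$. The refinements of rank one below $\tau$ are $[i,s]$, $[i,t]$ and $[i,s+t]$. So $\Phi_*\tau$ splits only $\lambda_i'$, into three parts $s_1\le s_2\le s_3$. The refinements of rank one below it have parameters $s_1\le s_2\le\min\{s_1+s_2,s_3\}$. Comparing the two lists gives
\[
g_i(s+t)=\min\{h,\lambda_i'-h\},\qquad\text{where }h=g_i(s)+g_i(t).
\]
The left side is less than $\lambda_i'/2$, so $h\ne\lambda_i'/2$. The set of pairs $(s,t)$ is connected and $h$ is small near $(0,0)$. So $h<\lambda_i'/2$ throughout, and $g_i(s+t)=g_i(s)+g_i(t)$. Being continuous, $g_i$ is linear.
\end{proof}

\begin{prop}\label{prop.weights}
$\wt\Phi(\mu)=\wt\mu$ for every finitely supported $\mu\in U$.
\end{prop}

\begin{proof}
By continuity we may assume $\mu\in G_k$ with $k\geq2$. Fix $i\ne j$ and a small $\eps$, so that $\mu_s=\mu+s(\delta_{x_j}-\delta_{x_i})\in G_k$ for $|s|\le\eps$. Let $\theta_i(s)$ and $\theta_j(s)$ be the ratios that Lemma \ref{lem.linear} attaches to the atoms $x_i$ and $x_j$ of $\mu_s$. Choose a Lipschitz curve $\gamma:[0,1]\to M$ from $x_i$ to $x_j$ whose interior avoids $\supp\mu$.

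Let $-\eps\le s<s'\le\eps$ and $t=s'-s$. The curve $u\mapsto\mu_s+t(\delta_{\gamma(u)}-\delta_{x_i})$ goes from $\mu_s$ to $\mu_{s'}$. It stays in $U$ if $\eps$ is small, and it lies in $\Delta_{k+1}$ for $0<u<1$. So its image has constant weights for $0<u<1$. The weights of the measures $\Phi(\mu_s)$ are bounded below and the ratios are bounded above. Hence, for small $\eps$, Lemma \ref{lem.linear} shows that the least weight of the image is $\theta_i(s)t$ near $u=0$ and $\theta_j(s')t$ near $u=1$.

Thus $\theta_i(s)=\theta_j(s')$ whenever $s<s'$, and
\[
\theta_i(0)=\theta_j(\eps)=\theta_i(-\eps)=\theta_j(0).
\]
So all the ratios of $\mu$ agree. They equal $1$ because both measures have total mass $1$.
\end{proof}

\subsection{The transport maps.}
Let $\Omega=[0,1]$ with Lebesgue measure. Let $L^2(\Omega;M)$ be the complete metric space of random variables in $M$, with distance $D(\xi,\xi')=(\E\,d^2(\xi,\xi'))^{1/2}$. Let $\tilde U$ and $\tilde V$ be the open sets of random variables with law in $U$ and in $V$.

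For generic $\mu\in U$, Proposition \ref{prop.weights} gives a unique weight-preserving bijection $T_\mu:\supp\mu\to\supp\Phi(\mu)$. Define $\tilde\Phi(\xi)=T_{\Law(\xi)}\circ\xi$ on the dense set of $\xi\in\tilde U$ with generic law.

\begin{lem}\label{lem.lift}
If $\xi,\xi'\in\tilde U$ have generic laws and $D(\xi,\xi')<\dist(\Law(\xi),U^c)$, then $D(\tilde\Phi\xi,\tilde\Phi\xi')\le bD(\xi,\xi')$.
\end{lem}

\begin{proof}
Let $(x_i,x_i')$, $1\le i\le k$, be the distinct values of $(\xi,\xi')$, and let $\lambda_i$ be their probabilities. By Observation \ref{Obs.labels}, both sides of the inequality vary continuously when we slightly modify the sets on which these values are taken. So we may assume that the $2^k$ sums of subsets of the $\lambda_i$ are distinct. Then $y\mapsto\sum\lambda_i\delta_{y_i}$ is injective on the compact space $N^k$, and so it is an embedding.

Let $\gamma_i:[0,1]\to M$ be a minimizing geodesic from $x_i$ to $x_i'$. The curve $\mu_s=\sum\lambda_i\delta_{\gamma_i(s)}$ is $D(\xi,\xi')$-Lipschitz and consists of generic measures in $U$. Put $y_i(s)=T_{\mu_s}(\gamma_i(s))$. Then $\Phi(\mu_s)=\sum\lambda_i\delta_{y_i(s)}$, so $y(s)$ is continuous.

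Two distinct geodesics agree at only finitely many times in $[0,1]$. Outside a finite set of times the points $y_i(s)$ are therefore distinct. There, by Observation \ref{Obs.labels}, $y$ is locally $bD(\xi,\xi')$-Lipschitz for the distance $(\sum\lambda_id^2(y_i,y_i'))^{1/2}$. By continuity $y$ is $bD(\xi,\xi')$-Lipschitz on $[0,1]$. Now compare $y(0)$ with $y(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:B}]
By Lemma \ref{lem.lift} for $\Phi$ and $\Phi^{-1}$, the map $\tilde\Phi$ extends to a homeomorphism $\tilde U\to\tilde V$ with $\Law(\tilde\Phi\xi)=\Phi(\Law\xi)$ and
\begin{equation}\label{eq.lift}
aD(\xi,\xi')\le D(\tilde\Phi\xi,\tilde\Phi\xi')\le bD(\xi,\xi')\quad\text{if }D(\xi,\xi')<r(\Law\xi).
\end{equation}
For every measure-preserving automorphism $g$ of $\Omega$ we have $\tilde\Phi(\xi\circ g)=\tilde\Phi(\xi)\circ g$, because this holds on a dense set.

We now use the exchange argument of \cite{CSS}. Let $\xi$ have law $\mu\in U$, and let $(x,y)\neq(x',y')$ lie in the support $\Gamma$ of $\Law(\xi,\tilde\Phi\xi)$. Choose disjoint sets $E,E'\subset\Omega$ of the same small positive measure on which $(\xi,\tilde\Phi\xi)$ is $\delta$-close to $(x,y)$ and to $(x',y')$ respectively. Let $g$ exchange $E$ and $E'$ and fix the rest of $\Omega$. Apply \eqref{eq.lift} to $\xi$ and $\xi\circ g$, divide by the square root of the measure of $E\cup E'$, and let $\delta\to0$. We get
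\[
a\,d(x,x')\le d(y,y')\le b\,d(x,x').
\]
The compact set $\Gamma$ projects onto $\supp\mu$ and onto $\supp\Phi(\mu)$. So it is the graph of an $(a,b)$-bi-Lipschitz bijection $T_\mu$ between them, and $\tilde\Phi\xi=T_\mu\circ\xi$.

Any other random variable with law $\mu$ is a limit of variables $\xi\circ g$. To see this, match the preimages of the cells of a fine partition of $M$. Hence $T_\mu$ depends only on $\mu$. Finally, every plan is the joint law of a pair $(\xi,\xi')$, so \eqref{eq.lift} gives \eqref{eq.plans}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
Push-forward gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is trivial. Assume (3) and take $\mu\in U$ of full support. Then $T_\mu$ is an $(a,b)$-bi-Lipschitz embedding of $M$ into $N$, so $\dim M\le\dim N$. By symmetry the dimensions agree. The image of $T_\mu$ is compact, and it is open by invariance of domain. So it is all of $N$.
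\end{proof}

\begin{example}\label{ex.meanfield}
The dependence of $T_\mu$ on $\mu$ cannot be removed. Let $\phi_t$ be the flow of a non-zero smooth vector field on $M$, and let $f\neq0$ be a smooth function whose support is disjoint from that of the field. Put $t(\mu)=\int f\,d\mu$. The map $\mu\mapsto(\phi_{t(\mu)})_\#\mu$ is Lipschitz and preserves $t(\mu)$. So it has the Lipschitz inverse $\mu\mapsto(\phi_{-t(\mu)})_\#\mu$. It fixes every Dirac delta but is not the identity.
\end{example}

\subsection{Local isometries.}
For isometries this dependence disappears.

\begin{proof}[Proof of Theorem \ref{teo:C}]
Here $a=b=1$, so $T_\mu:M\to N$ is an isometry whenever $\mu$ has full support. Let $\mu,\mu'\in U$ have full support, with $\W(\mu,\mu')<r(\mu)$. Put $g=T_\mu^{-1}T_{\mu'}$ and
\[
R(x,x')=d^2(x,gx')-d^2(x,x').
\]
By \eqref{eq.plans}, $\int R\,d\pi=0$ for every plan from $\mu$ to $\mu'$ of cost less than $r(\mu)^2$. Mixing a small multiple of an arbitrary plan with an optimal one shows that the same is true for all plans.

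Apply this to the plans $(1+\eps\varphi(x)\psi(x'))\,\mu\otimes\mu'$, where $\varphi$ and $\psi$ are bounded and have mean zero for $\mu$ and $\mu'$ respectively. Then let $\varphi\mu$ and $\psi\mu'$ tend to differences of Dirac deltas. We find that $R(x,x')-R(z,x')$ does not depend on $x'$.

Fix $x$ and put $D_j=d^2(x,g^jx)$ for $j\in\mathbb Z$. Then
\[
D_{j+1}-2D_j+D_{j-1}=R(x,g^jx)-R(gx,g^jx)
\]
does not depend on $j$. Since $D_0=0$ and $D_{-1}=D_1$, we get $D_j=j^2D_1$. As $M$ is bounded, $D_1=0$. So $g$ is the identity and $T_\mu=T_{\mu'}$.

Thus every point of $U$ has a neighbourhood in which all measures of full support have the same map $T_\mu$. These measures are dense and $U$ is connected, so a single isometry $F$ serves for all of them. By continuity $\Phi=F_\#$ on $U$.
\end{proof}

\end{document}
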